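\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\dbar}{\bar\partial}
\newcommand{\dbarb}{\bar\partial_b}
\newcommand{\dbarbs}{\bar\partial_b^*}
\newcommand{\Lb}{\bar L}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\En}{\mathcal{E}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\CRP}[1]{\textup{(CR-}$P_{#1}$\textup{)}}
\newcommand{\CRD}[1]{\textup{(CR-}$D_{#1}$\textup{)}}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Rre}{Re}
\DeclareMathOperator{\Imm}{Im}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Compactness without property (P)]{Compactness of the Complex Green Operator without Property (P)}
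\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a sufficient condition for compactness of the complex Green operator on a pseudoconvex CR-manifold of hypersurface type that is strictly weaker than property \CRP{q}, in every dimension and at every form level. The new condition asks for weights only on sets that are disjoint from a short translate of themselves in the totally real direction. It is necessary as well as sufficient on three dimensional manifolds, and it characterizes compactness of the $\dbar$-Neumann operator on $(0,n-1)$-forms in $\C^n$. We also construct a smooth, bounded, pseudoconvex domain in $\C^2$ whose $\dbar$-Neumann and complex Green operators are compact although properties $(P)$ and $(\tilde P)$ both fail.
\end{abstract}

\maketitle

\section{Introduction and Results}

In this article, we weaken the hypothesis of Raich's compactness theorem for the complex Green operator \cite{Rai10}. We introduce a potential theoretic condition, called \CRD{q}, and show that property \CRP{q} is needed only on the part of the manifold where \CRD{q} fails. In dimension three, the new condition is equivalent to compactness. We then show by example that it is strictly weaker than the old one.

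Let $M\subset\C^N$ be a smooth, compact, orientable, weakly pseudoconvex CR-manifold of hypersurface type and real dimension $2n-1$. The operator $\dbarb$ has closed range in $L^2$ in every degree. This is due to Nicoara \cite{Nic06} when $n\geq3$ and to Baracco \cite{Bar12} in general; see also \cite[Theorem 2]{BS17}. The Kohn Laplacian on $(0,q)$-forms therefore has a bounded inverse modulo its kernel, the complex Green operator $G_q$.

The standard sufficient conditions for compactness descend from Catlin's property $(P)$ \cite{Cat84} and McNeal's variant $(\tilde P)$ \cite{McN02} for the $\dbar$-Neumann operator $N_q$. Raich and Straube \cite{RS08} proved that $(P_q)$ and $(P_{n-1-q})$ make $G_q$ compact on the boundary of a domain. Raich \cite{Rai10} proved this for $M$ as above, with $n\geq3$ and $1\leq q\leq n-2$, under the conditions \CRP{q} and \CRP{n-1-q}. Straube \cite{Str12} removed orientability and showed that \CRP{q} is equivalent to $(P_q)$. Khanh, Pinton, and Zampieri \cite{KPZ12} treated the degrees $0$ and $n-1$. A different criterion, in terms of complex tangential flows, is due to Munasinghe and Straube \cite{MS12}.

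Much less is known about necessity. Property $(P_q)$ is necessary for compactness of $N_q$ on convex domains \cite{FS98}. Christ and Fu \cite{CF05} proved that $(P)$ is necessary on smooth Hartogs domains in $\C^2$, and they gave a nonsmooth Hartogs counterexample. Recently, Wang, Yuan, and Zhang \cite{WYZ26} found a smooth domain in $\C^3$ for which $N_1$ and $G_1$ are compact although the boundary contains an analytic disc. That cannot happen in $\C^2$, where a disc obstructs compactness \cite{FS01}. As far as I know, it has remained open whether compactness implies $(P)$ for smooth domains in $\C^2$.

Property \CRD{q} is stated in Definition \ref{defn:D}. Roughly, it requires weights with self-bounded gradient and large Hessian in the most degenerate directions of the Levi form. It requires them only on \emph{displaceable} sets. These are compact sets that lie near the degenerate points and are disjoint from one of their short translates in the totally real direction. Our main result is the following.

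\begin{thm}\label{thm:main}
Let $M\subset\C^N$ be a smooth, compact, orientable, weakly pseudoconvex CR-manifold of hypersurface type of real dimension $2n-1\geq3$. Let $0\leq q\leq n-1$ and $p=\max\{1,\min\{q,n-1-q\}\}$. Assume:
\begin{itemize}
\item[$(H_p)$] There is a compact set $E\subset M$, possibly empty, that satisfies \CRP{p}, and $M$ satisfies \CRD{p} at every point of $M\setminus E$.
\end{itemize}
Then $G_q$ is compact on $L^2_{0,q}(M)$. If $1\leq q\leq n-2$ and $s\geq0$, then in addition
\begin{enumerate}\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\dbarb$ and $\dbarbs$ have closed range on $H^s_{0,q}(M)$,
\item $G_q$ is compact on $H^s_{0,q}(M)$,
\item the space of harmonic $(0,q)$-forms is finite dimensional.
\end{enumerate}
\end{thm}

The theorem of \cite{Rai10} is the case $E=M$ and $1\leq q\leq n-2$. The next result shows that in dimension three the hypothesis cannot be weakened further. Let $W(M)$ be the space of $f\in L^2(M)$ such that $Lf$ and $\Lb f$ are in $L^2(M)$ for every smooth section $L$ of $T^{1,0}(M)$.

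\begin{thm}\label{thm:iff}
For $M$ as in Theorem \ref{thm:main}, the following are equivalent.
\begin{itemize}
\item[(a)] $M$ satisfies \CRD{n-1} at every point.
\item[(b)] $W(M)$ embeds compactly in $L^2(M)$.
\end{itemize}
If $M$ has dimension three, they are also equivalent to:
\begin{itemize}
\item[(c)] $G_0$ is compact or, what is the same, $G_1$ is compact.
\end{itemize}
If $M$ bounds a smooth, bounded, pseudoconvex domain $\Omega\subset\C^n$, $n\geq2$, then \textup{(a)} and \textup{(b)} are also equivalent to:
\begin{itemize}
\item[(d)] $N_{n-1}$ is compact on $\Omega$.
\end{itemize}
\end{thm}

The new point is the potential theoretic condition (a). The equivalence of (b) and (d) in $\C^2$ is due to Matheos \cite{Mat97} (see \cite[Section 2.1]{CF05}), and the general relation between estimates on a domain and on its boundary is developed in \cite{Koh02,Kha16}.

\begin{thm}\label{thm:example}
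For every $n\geq2$ and $1\leq p\leq n-1$, there is a smooth, bounded, pseudoconvex domain $\Omega\subset\C^n$ whose boundary satisfies $(H_p)$ but none of \CRP{p}, $(P_p)$, and $(\tilde P_p)$. If $p=n-1$, then $N_{n-1}$ is compact on $\Omega$.
\end{thm}

Thus Theorem \ref{thm:main} is a strict improvement for every $n$ and $q$. The case $n=2$ answers the question above.

\begin{cor}\label{cor:C2}
There is a smooth, bounded, pseudoconvex domain in $\C^2$ such that $N_1$, $G_0$, and $G_1$ are compact, while $(P)$ and $(\tilde P)$ both fail.
\end{cor}

One would also like to characterize compactness of $G_q$ when $n\geq3$. I have not done so. I do not claim that $(H_p)$ is necessary in that range, or that it covers the example of \cite{WYZ26}.

Theorem \ref{thm:main} is proved with Kohn's microlocal decomposition, as in \cite{Nic06,Rai10}. The restriction on the vector fields in \CRD{q}, and the estimate it yields, follow \cite{MS12}. The new step is that a function oscillating at a single frequency can be truncated to displaceable sets without losing much of its norm.

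The examples build on the construction of Christ and Fu \cite{CF05}. The Levi form is concentrated over many tiny discs in the $z$-plane, and compactness comes from the holonomy around these discs (the Aharonov--Bohm effect). On a Hartogs domain the holonomies commute. Smoothness then allows too few discs to affect every frequency, which is why $(P)$ is necessary there. We twist the fibers, as in the worm domain \cite{DF77}, so that the holonomies are affine maps that do not commute. Their iterated commutators are translations, and a small number of discs produces translations of every small dyadic length.

\section{Definitions and Notation}

\subsection{The Levi form and the CR Hessian}
Throughout, $M$ is as in Theorem \ref{thm:main} and $m=n-1$. Let $T$ be a purely imaginary unit vector field orthogonal to the complex tangent bundle. A \emph{frame patch} is an open set with an orthonormal frame $L_1,\dots,L_m$ of $T^{1,0}(M)$ and dual frame $\omega_1,\dots,\omega_m$. There
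\[
[L_j,\Lb_k]=c_{jk}T+\sum_\ell\big(d^\ell_{jk}L_\ell-\bar d^\ell_{kj}\Lb_\ell\big).
\]
The sign of $T$ is chosen so that the Levi form $c=(c_{jk})$ is positive semidefinite. Let $\sigma_q$ be the sum of its $q$ smallest eigenvalues. The CR Hessian of a real function $\lam$ is the Hermitian form
\[
\lam_{jk}=\tfrac12(L_j\Lb_k+\Lb_kL_j)\lam+\tfrac12\sum_\ell\big(d^\ell_{jk}L_\ell+\bar d^\ell_{kj}\Lb_\ell\big)\lam .
\]
If $\lam$ is defined near $M$ in $\C^N$, Cartan's formula gives
\begin{equation}\label{eq:hess}
\p\dbar\lam(L_j,\Lb_k)=\lam_{jk}+\tfrac12c_{jk}\,(\p\lam-\dbar\lam)(T).
\end{equation}
Using another transversal field in place of $T$ multiplies $c$ by a positive function and changes the CR Hessian by a multiple of $c$. This has no effect on the definitions below.

A Hermitian matrix $h$ acts on $(0,q)$-forms by
$\langle h^{(q)}u,u\rangle=\sum'_{|K|=q-1}\sum_{j,k}h_{jk}u_{jK}\overline{u_{kK}}$.
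The smallest eigenvalue of $h^{(q)}$ is the sum of the $q$ smallest eigenvalues of $h$ \cite[Lemma 4.7]{Str10}. We write $\lam^{(q)}$ when $h$ is the CR Hessian of $\lam$. Finally, $\|\cdot\|$ is the $L^2$ norm and $Q(u)=\|\dbarb u\|^2+\|\dbarbs u\|^2$.

\subsection{Properties \CRP{q} and \CRD{q}}
The first definition is that of \cite{Rai10}, stated for subsets.

\begin{defn}\label{defn:P}
A compact set $E\subset M$ satisfies \textbf{property} \CRP{q} if for every $A>0$ there are a constant $A_0$ and a smooth function $\lam$ near $E$ such that $0\leq\lam\leq1$ and $\lam^{(q)}+A_0c^{(q)}\geq A$.
\end{defn}

By \eqref{eq:hess}, $(P_q)$ implies \CRP{q}.

A \emph{transverse chart} is a coordinate patch $U\subset\R^{2n-1}$ with coordinates $(x',t)$ such that $\p_t$ is nowhere complex tangential. Let $\bt$ be the unit vector in the $t$ direction. At level $q$, a compact set $F\subset U$ is \emph{$r$-displaceable} if
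\[
\sigma_q<r\ \text{ on }F\qquad\text{and}\qquad F\cap(F+h\bt)=\emptyset\ \text{ for some }0<h<r .
\]
All sufficiently small compact neighborhoods of such a set are again $r$-displaceable.

\begin{defn}\label{defn:D}
$M$ satisfies \textbf{property} \CRD{q} at $x$ if there are a transverse chart $U\ni x$ and finitely many smooth sections $Z_i$ of $T^{1,0}(U)$ such that:
\begin{enumerate}
\item $c(Z_i,\bar Z_i)\leq C\sigma_q$ on $U$ for some constant $C$;
\item for every $A>0$ there is an $r>0$ such that each $r$-displaceable set $F\subset U$ admits a smooth real function $\lam$ near $F$ with
\[
\sum_i\Big(\tfrac12(Z_i\bar Z_i+\bar Z_iZ_i)\lam-|Z_i\lam|^2\Big)\geq A\quad\text{on }F.
\]
\end{enumerate}
\end{defn}

When $q=n-1$, and in particular in dimension three, condition (1) holds for all vector fields once $U$ is shrunk. At a point where $\sigma_q>0$, property \CRD{q} holds trivially. Both properties pass from $q$ to $q+1$.

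\section{Computations in Local Coordinates}

\subsection{Pseudodifferential operators and test sequences}
Let $\xi_T$ be the principal symbol of $T$. The nonzero covectors that annihilate the complex tangent bundle form a set $\Sigma=\Sigma^+\cup\Sigma^-$, where $\xi_T=\pm|\xi|$ on $\Sigma^\pm$. Put $\Gamma=\{\xi_T\geq|\xi|/2\}$. Fix a scalar pseudodifferential operator $\Psi^+$ of order zero, with microsupport in $\Gamma$, that agrees with the identity microlocally near $\Sigma^+$. Set $\Psi^-f=\overline{\Psi^+\bar f}$ and $\Psi^0=I-\Psi^+-\Psi^-$.

For a form $u$ supported in a frame patch, let these operators act on the coefficients, and set $u^\pm=\tilde\zeta\Psi^\pm u$ and $u^0=\tilde\zeta\Psi^0u$. Here $\tilde\zeta$ is a cutoff in the patch that equals one near $\supp u$.

A \emph{test sequence} is a sequence $u_\nu\in\Dom(\dbarb)\cap\Dom(\dbarbs)$ of $(0,q)$-forms that tends to zero weakly in $L^2$ and has $Q(u_\nu)$ bounded. By Friedrichs' lemma we may take its terms to be smooth. Operators of order zero with scalar principal symbol preserve test sequences. The system $\dbarb\oplus\dbarbs$ is elliptic off $\Sigma$, so Rellich's lemma gives
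\begin{equation}\label{eq:ell}
\|Ru_\nu\|\to0\quad\text{if $R$ has order zero and its microsupport misses }\Sigma .
\end{equation}
We say that a test sequence \emph{vanishes at} $\Sigma^+$ if $\|(\zeta u_\nu)^+\|\to0$ for every cutoff $\zeta$ supported in a frame patch. By \eqref{eq:ell}, we then have $\|Ru_\nu\|\to0$ whenever $R$ has order zero and its microsupport misses $\Sigma^-$. The same applies with the signs exchanged. A test sequence that vanishes at both $\Sigma^+$ and $\Sigma^-$ tends to zero in norm.

A test sequence of smooth forms is \emph{positive} if it is supported in a fixed compact subset of a frame patch and $Ru_\nu\to0$ in $C^\infty$ for every $R$ whose microsupport misses $\Gamma$. For example, $(\zeta u_\nu)^+$ is positive. Multiplication by a smooth function preserves positivity.

Fix a scalar operator $P$ of order $1/2$ whose principal symbol is $\sqrt{\xi_T}$ near $\Gamma$. We multiply it by a cutoff that equals one near the supports in question. If $H$ is a smooth Hermitian matrix function, then the principal symbol of $HT-P^*HP$ vanishes near $\Gamma$ over these supports. Hence, for positive sequences,
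\begin{equation}\label{eq:P}
\big|\Rre(HTv_\nu,v_\nu)-(HPv_\nu,Pv_\nu)\big|\leq C_H\|v_\nu\|^2+o(1).
\end{equation}
The constant $C_H$ depends only on $H$ and on the compact set containing the supports.

\subsection{The weighted estimate}
Let $\|\cdot\|_\lam$ be the norm of $L^2(M,e^{-\lam})$ and let $\dbar^*_{b,\lam}=e^\lam\dbarbs e^{-\lam}$. Write $\bar\nabla u$ for the collection of derivatives $\Lb_ju_J$.

\begin{lem}\label{lem:weighted}
Let $u_\nu$ be a positive test sequence of $(0,q)$-forms, $1\leq q\leq m$. Let $\lam$ be smooth and real, and put $v_\nu=e^{-\lam/2}u_\nu$. Then
\begin{multline*}
\tfrac12\|\bar\nabla u_\nu\|_\lam^2+(c^{(q)}Pv_\nu,Pv_\nu)+(\lam^{(q)}v_\nu,v_\nu)\\
\leq2\|\dbarb u_\nu\|_\lam^2+2\|\dbar^*_{b,\lam}u_\nu\|_\lam^2+C\|v_\nu\|^2+o(1),
\end{multline*}
where $C$ does not depend on $\lam$.
\end{lem}

\begin{proof}
We omit $\nu$. Let $\delta_j=L_j-(L_j\lam)$. Up to a term of order zero that does not involve $\lam$, the weighted adjoint of $\Lb_j$ is $-\delta_j$. Let $Du$ and $\vartheta u$ be the forms obtained from $\dbarb u$ and $\dbar^*_{b,\lam}u$ by discarding such terms. Then
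\[
\|Du\|_\lam^2+\|\vartheta u\|_\lam^2=\|\bar\nabla u\|_\lam^2+\sideset{}{'}\sum_K\sum_{j,k}\Big[(\delta_ju_{jK},\delta_ku_{kK})_\lam-(\Lb_ku_{jK},\Lb_ju_{kK})_\lam\Big].
\]
Call a term an error if it is $O(\|u\|_\lam(\|\bar\nabla u\|_\lam+\|u\|_\lam))$ with a constant independent of $\lam$. If $a$ is a fixed smooth function, integration by parts shows that $(a\delta_\ell u_J,u_{J'})_\lam$ is an error. Two integrations by parts show that the square bracket equals $([\delta_j,\Lb_k]u_{jK},u_{kK})_\lam$ plus errors. Moreover,
\[
[\delta_j,\Lb_k]=c_{jk}\big(T-\tfrac12(T\lam)\big)+\lam_{jk}+\sum_\ell\big(d^\ell_{jk}\delta_\ell-\bar d^\ell_{kj}\Lb_\ell\big),
\]
and $T-\frac12(T\lam)=e^{\lam/2}Te^{-\lam/2}$. Up to errors, we conclude that
\[
\|Du\|_\lam^2+\|\vartheta u\|_\lam^2=\|\bar\nabla u\|_\lam^2+\Rre(c^{(q)}Tv,v)+(\lam^{(q)}v,v).
\]
Apply \eqref{eq:P} to the positive sequence $v_\nu$ and absorb the errors.
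\end{proof}

\begin{cor}\label{cor:max}
Let $u_\nu$ be a positive test sequence of $(0,q)$-forms, $1\leq q\leq m$. Then $c^{(q)}u_\nu\to0$ and $\sigma_qu_\nu\to0$ in $L^2$. If $Z$ is a $(1,0)$ vector field with $c(Z,\bar Z)\leq C\sigma_q$ near the supports, then $Zu_\nu$ and $\bar Zu_\nu$ are bounded in $L^2$.
\end{cor}

\begin{proof}
Take $\lam=0$ in Lemma \ref{lem:weighted}. Then $\|\bar\nabla u_\nu\|$ and $(c^{(q)}Pu_\nu,Pu_\nu)$ are bounded. Since $c^{(q)}\geq0$, the sequence $c^{(q)}Pu_\nu$ is bounded in $L^2$, and hence so is $Pc^{(q)}u_\nu$. As $P$ is elliptic on $\Gamma$, the sequence $c^{(q)}u_\nu$ is bounded in $H^{1/2}$ and so tends to zero in $L^2$. Also, $\sigma_q|u|\leq|c^{(q)}u|$.

Finally, integration by parts gives
\[
\|Zu\|^2=\|\bar Zu\|^2+\Rre(c(Z,\bar Z)Tu,u)+O\big(\|u\|(\|\bar\nabla u\|+\|u\|)\big).
\]
By \eqref{eq:P}, the middle term is at most $C(c^{(q)}Pu,Pu)+O(1)$.
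\end{proof}

\section{The Basic Estimate}

This section is devoted to the following microlocal compactness statement.

\begin{prop}\label{prop:basic}
Assume $(H_p)$ for some $1\leq p\leq m$, and let $u_\nu$ be a test sequence of $(0,q)$-forms. If $q\geq p$, it vanishes at $\Sigma^+$. If $m-q\geq p$, it vanishes at $\Sigma^-$.
\end{prop}

\subsection{Weights on displaceable sets}
Fix a transverse chart $U$ and fields $Z_i$, and let $X_i$ run over their real and imaginary parts. After shrinking $U$, we may assume that the $X_i$ extend to compactly supported fields on $\R^d$, $d=2n-1$. In this subsection and the next, norms are taken with respect to Lebesgue measure. Put
\[
\mathcal L=\sum_iX_i^2,\qquad \En(v)=\sum_i\|X_iv\|^2 .
\]
With $\varphi=e^{-\lam}$, the inequality in Definition \ref{defn:D} reads $\mathcal L\varphi\leq-A\varphi$ on $F$. The next lemma is a version of the classical relation between positive supersolutions and the first eigenvalue. It requires proof because $\mathcal L$ need not be hypoelliptic.

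\begin{lem}\label{lem:dual}
Condition \textup{(2)} of Definition \ref{defn:D} holds if and only if for every $A>0$ there is an $r>0$ such that
\begin{equation}\label{eq:FK}
A\|v\|^2\leq\En(v)\quad\text{for all real $v\in C_c^\infty(U)$ with $r$-displaceable support.}
\end{equation}
\end{lem}

By mollification, \eqref{eq:FK} extends to Lipschitz functions.

\begin{proof}
Suppose that $\varphi>0$ and $\mathcal L\varphi\leq-A\varphi$ on $\supp v$. Put $b_i=X_i\varphi/\varphi$. Integrating by parts,
\[
A\|v\|^2\leq-\int\frac{v^2}{\varphi}\mathcal L\varphi=\sum_i\int\big(2X_iv+v\operatorname{div}X_i\big)vb_i-v^2b_i^2\leq2\En(v)+C\|v\|^2 .
\]
This proves one direction.

Conversely, suppose that an $r$-displaceable set $F$ admits no weight with constant $A$. Then the convex cone
$\{(\mathcal L\varphi+A\varphi)|_F:\varphi\in C^\infty(\R^d),\ \varphi>0\}$
contains no strictly negative function. The Hahn--Banach theorem gives a nonzero positive measure $\mu$ on $F$ with
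\begin{equation}\label{eq:HB}
\int(\mathcal L\varphi+A\varphi)\,d\mu\geq0\quad\text{for all smooth }\varphi\geq0 .
\end{equation}
Let $k\geq0$ be a mollifier supported in the unit ball, with $k(0)>0$. Put $K(x,y)=\delta^{-d}k((y-x)/\delta)$ and $v(y)=\int K(x,y)\,d\mu(x)$. For small $\delta$, the support of $v$ is $r$-displaceable.

Let $S_i=X_{i,x}+X_{i,y}$, where the second subscript indicates the variable. The coefficients of $X_i$ and their derivatives differ by $O(\delta)$ at $x$ and $y$. Therefore $|S_iK|+|S_i^2K|\leq C\delta^{-d}$. The functions
\[
g_i=\int S_iK\,d\mu(x),\qquad g_0=\sum_i\int S_i^2K\,d\mu(x)
\]
are thus bounded by $C\delta^{-d}\mu(B(y,\delta))$. This is at most a constant times a sum of boundedly many translates of $v$, so these functions have $L^2$ norm at most $C\|v\|$. Since $X_{i,y}^2=X_{i,x}^2+2X_{i,y}S_i-S_i^2$, inequality \eqref{eq:HB} gives
\[
\mathcal Lv\geq-Av+2\sum_iX_ig_i-g_0 .
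\]
Multiplying by $v\geq0$ and integrating by parts, we obtain $\En(v)\leq(2A+C)\|v\|^2$, with $C$ independent of $F$ and $\delta$. This contradicts \eqref{eq:FK} if $r$ was chosen for the constant $2A+C+1$.
\end{proof}

\subsection{Truncation to displaceable sets}

\begin{lem}\label{lem:trunc}
Suppose that $M$ satisfies \CRD{q} at $x$, with a chart $U$ as above. If $u_\nu$ is a positive test sequence of $(0,q)$-forms and $\chi\in C_c^\infty(U)$, then $\|\chi u_\nu\|\to0$.
\end{lem}

\begin{proof}
Fix $A$ and let $r$ be as in \eqref{eq:FK}. Constants written $C$ do not depend on $A$, while those written $C_A$ may. Choose cutoffs $0\leq\kappa,\kappa'\leq1$ supported in $U\cap\{\sigma_q<r\}$ so that $\kappa=1$ near $\supp\chi\cap\{\sigma_q=0\}$ and $\kappa'=1$ near $\supp\kappa$. Let $f_\nu$ be the real or imaginary part of a coefficient of $\kappa\chi u_\nu$. By Corollary \ref{cor:max}, $(1-\kappa)\chi u_\nu$ and $|\nabla\kappa|\chi u_\nu$ tend to zero, and
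\begin{equation}\label{eq:fbd}
\limsup_\nu\big(\En(f_\nu)+\|f_\nu\|^2\big)\leq C .
\end{equation}
It suffices to show that $\limsup\|f_\nu\|^2\leq C/A$.

\emph{Frequency decomposition.} Since $\p_t$ is transversal, the part of $\Sigma$ over $\supp\chi$ lies in the interior of a cone $\mathcal C=\{|\xi'|\leq C|\xi_t|\}$. Choose a real, even $\psi\in C_c^\infty(\R^d)$ supported in $\{2\pi/3<|\xi_t|<4\pi/3\}$, with $\int_0^\infty\psi(h\xi)^2\,dh/h\geq1$ on $\mathcal C\setminus\{0\}$. The $L^2$ norm of $\hat f_\nu$ tends to zero outside $\mathcal C$ by \eqref{eq:ell}, and on bounded sets by weak convergence. For every fixed $r'>0$ it follows that
\begin{equation}\label{eq:LP1}
\|f_\nu\|^2\leq\int_0^{r'}\|\psi(hD)f_\nu\|^2\,\frac{dh}h+o(1).
\end{equation}
We also have
\begin{equation}\label{eq:LP2}
\int_0^\infty\Big(\En(\psi(hD)f)+\|\psi(hD)f\|^2\Big)\frac{dh}h\leq C\big(\En(f)+\|f\|^2\big).
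\end{equation}
Indeed, the Fourier transform of $[a\p_k,\psi(hD)]f$ is a constant times
\[
\int\hat a(\xi-\eta)\,\eta_k\big(\psi(h\eta)-\psi(h\xi)\big)\hat f(\eta)\,d\eta,
\]
and the norm of $\psi(h\eta)-\psi(h\xi)$ in $L^2(dh/h)$ is at most $C|\xi-\eta|/|\eta|$. The inequalities of Minkowski and Young now give \eqref{eq:LP2}.

\emph{A single frequency.} Fix $h<r$. Put $g=\psi(hD)f_\nu$ and $g_1(x)=g(x+h\bt)$. Both are real. Because $\cos(h\xi_t)\leq-1/2$ on $\supp\hat g$, we have $(g,g_1)\leq-\frac12\|g\|^2$. Because $h\|\nabla g\|\leq C\|g\|$, we have $\En(g_1)\leq C(\En(g)+\|g\|^2)$. Define
\[
w_+=\max\{0,\min\{g,-g_1\}\},\qquad w_-=\max\{0,\min\{-g,g_1\}\} .
\]
Then $0\leq w_\pm\leq|g|$ and $\En(w_\pm)\leq C(\En(g)+\|g\|^2)$. The pointwise inequality $-gg_1\leq(w_++w_-)\max\{|g|,|g_1|\}$ gives
\[
\|g\|^2\leq8\big(\|w_+\|^2+\|w_-\|^2\big).
\]
If $w_+(x)>0$, then $g(x+h\bt)<0$, so $w_+(x+h\bt)=0$. The same reasoning applies to $w_-$. Hence $\kappa'\max\{0,w_\pm-\ep\}$ has $r$-displaceable support for each $\ep>0$. Letting $\ep\to0$ in \eqref{eq:FK} gives $A\|\kappa'w_\pm\|^2\leq\En(\kappa'w_\pm)$.

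The set $\{\kappa'\neq1\}$ is at a positive distance from $\supp f_\nu$, so the $L^2$ norm of $g$ on this set is at most $C_Ah\|f_\nu\|$. Altogether,
\[
\|g\|^2\leq\frac CA\big(\En(g)+\|g\|^2\big)+C_Ah^2\|f_\nu\|^2 .
\]
Integrate against $dh/h$ over $(0,r')$, with $r'<r$. By \eqref{eq:fbd}--\eqref{eq:LP2},
$\limsup\|f_\nu\|^2\leq C/A+C_A(r')^2$. Let $r'\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:basic}}
Let $q\geq p$, so that $(H_q)$ holds. We must show that every positive test sequence $u_\nu$ of $(0,q)$-forms tends to zero. Passing to a subsequence, assume that $|u_\nu|^2dV$ converges weakly to a measure $\mu$. By Lemma \ref{lem:trunc}, $\mu$ is supported in $E$.

Given $A$, let $\lam_0$ be a weight as in Definition \ref{defn:P}. Extend it from a neighborhood of $E$ to a smooth function $M\to[0,1]$, and put $\lam=e^{\lam_0}/12$. Then $1/12\leq\lam\leq1/4$. Let $\iota u$ be the $(0,q-1)$-form with coefficients $\sum_j(L_j\lam_0)u_{jK}$. We have
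\[
\dbar^*_{b,\lam}u=\dbarbs u+\lam\,\iota u,\qquad
\langle\lam^{(q)}u,u\rangle=\lam\langle\lam_0^{(q)}u,u\rangle+\lam|\iota u|^2 .
\]
Since $4\lam^2\leq\lam$, Lemma \ref{lem:weighted} gives
\[
\int_M\lam e^{-\lam}\langle\lam_0^{(q)}u_\nu,u_\nu\rangle\,dV\leq C\big(Q(u_\nu)+\|u_\nu\|^2\big)+o(1),
\]
with $C$ independent of $A$. Now $c^{(q)}u_\nu\to0$, and $u_\nu\to0$ outside every neighborhood of $E$. The left side therefore has lower limit at least $A\mu(M)/16$. As $A$ is arbitrary, $\mu=0$.

For the second statement we use the duality between the levels $q$ and $m-q$ \cite{Koe04,RS08}. In a frame patch let $\tilde u=\sum'\ep_J\overline{u_J}\,\bar\omega_{J^c}$, where $\ep_J$ is the sign of the permutation $(J,J^c)$. This map exchanges $\dbarb$ and $\dbarbs$ up to signs and terms of order zero, so it preserves test sequences. It takes $u^-$ to $\tilde u^+$. Apply the first statement in degree $m-q$. \qed

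\section{Compactness Theorems for the Complex Green Operator}

\subsection{Proof of Theorem \ref{thm:main} when $1\leq q\leq n-2$}
By Proposition \ref{prop:basic}, every test sequence of $(0,q)$-forms tends to zero. Hence $\Dom(\dbarb)\cap\Dom(\dbarbs)$ embeds compactly in $L^2$. This gives (iii), compactness of $G_q$ on $L^2$, and the compactness estimate
\begin{equation}\label{eq:cpt}
\|u\|^2\leq\ep Q(u)+C_\ep\|u\|_{-1}^2\qquad\text{for every }\ep>0 .
\end{equation}
The passage from \eqref{eq:cpt} to compactness of $G_q$ on $H^s$ is the regularization argument of Kohn and Nirenberg \cite{KN65}. It is carried out for $G_q$ in \cite[Section 5.3]{Rai10}, where nothing beyond \eqref{eq:cpt} is used.

For (i), let $\Lambda=(I+\nabla^*\nabla)^{1/2}$ and $\Lambda_\delta=\Lambda^s(I+\delta\Lambda)^{-s}$. The commutators of $\Lambda_\delta$ with $\dbarb$ and $\dbarbs$, applied to $u$, have norm at most $C\|\Lambda_\delta u\|$ uniformly in $\delta$. Applying \eqref{eq:cpt} to $\Lambda_\delta u$ and letting $\delta\to0$ shows that
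\[
\|u\|_s\leq C(\|\dbarb u\|_s+\|\dbarbs u\|_s+\|u\|)
\]
whenever the right side is finite. This estimate, applied to solutions of minimal $L^2$ norm, gives (i).

\subsection{Proof of Theorem \ref{thm:main} when $q=0$ or $q=n-1$}
Here $p=1$. Let $q=0$, and let $u_\nu$ be a test sequence of functions orthogonal to $\ker\dbarb$. We must show that $u_\nu\to0$. By closed range, $u_\nu=\dbarbs v_\nu$ for a test sequence $v_\nu$ of $\dbarb$-closed $(0,1)$-forms. By Proposition \ref{prop:basic}, $u_\nu$ vanishes at $\Sigma^-$ and $v_\nu$ vanishes at $\Sigma^+$.

Let $Bu=\sum_\alpha(\zeta_\alpha u)^-$, where $\{\zeta_\alpha\}$ is a partition of unity subordinate to frame patches. Then
\[
\|u_\nu\|^2=(\dbarb u_\nu,(I-B)v_\nu)+(B^*u_\nu,u_\nu)+([\dbarbs,B]^*u_\nu,v_\nu).
\]
The operators $I-B$, $B^*$, and $[\dbarbs,B]^*$ have order zero. The microsupport of the first misses $\Sigma^-$, and those of the other two miss $\Sigma^+$. All three terms therefore tend to zero.

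For $q=m$, write $u_\nu=\dbarb v_\nu$ with $\dbarbs v_\nu=0$, and exchange the roles of $\Sigma^+$ and $\Sigma^-$. \qed

\subsection{Proof of Theorem \ref{thm:iff}}\label{sec:iff}
We show that $(H_m)$ implies (b), which includes (a)$\Rightarrow$(b). Let $f_\nu$ be real, bounded in $W(M)$, and weakly null. For a cutoff $\zeta$ in a frame patch, $\zeta f_\nu\,\bar\omega_1\wedge\dots\wedge\bar\omega_m$ is a test sequence. Proposition \ref{prop:basic} gives $(\zeta f_\nu)^+\to0$, and conjugation gives $(\zeta f_\nu)^-\to0$. By \eqref{eq:ell}, $f_\nu\to0$.

Assume (b). Take any small transverse chart and let $Z_i=L_i$, $1\leq i\leq m$. If \eqref{eq:FK} failed for some $A$ and every $r$, there would be functions $v_\nu$ and numbers $h_\nu\to0$ with
\[
\|v_\nu\|=1,\qquad\En(v_\nu)\leq A,\qquad\|v_\nu(\cdot+h_\nu\bt)-v_\nu\|^2=2 .
\]
This is impossible for a sequence that is precompact in $L^2$. So (a) holds by Lemma \ref{lem:dual}.

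Now let $n=2$. The operators $\dbarbs\dbarb$ and $\dbarb\dbarbs$ are unitarily equivalent off their kernels, so $G_0$ is compact if and only if $G_1$ is. Theorem \ref{thm:main} gives (a)$\Rightarrow$(c).

Assume (c), and let $f_\nu$ be real, bounded in $W(M)$, and weakly null. The component of $f_\nu$ orthogonal to $\ker\dbarb$ tends to zero. There are therefore smooth $g_\nu$ with $f_\nu-g_\nu\to0$ and $\dbarb g_\nu\to0$. Put $h_\nu=\Psi^+\overline{g_\nu}$. The commutator of $\Psi^+$ with a vector field has microsupport disjoint from $\Sigma$, so \eqref{eq:ell} gives $L_1h_\nu\to0$ locally in each frame patch.

Choose cutoffs in frame patches with $\sum\zeta_\alpha^2=1$, and let $\lam=A|z|^2$, where $z\in\C^N$. By \eqref{eq:hess}, $\lam_{11}\geq A-A_0c_{11}$ for some $A_0$. The sequence $u_\nu=\zeta_\alpha e^\lam h_\nu\bar\omega_1$ is a positive test sequence, and
\[
\|\dbar^*_{b,\lam}u_\nu\|_\lam\leq C\|e^{\lam/2}h_\nu\|+o(1)
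\]
with $C$ independent of $A$. Apply Lemma \ref{lem:weighted} and Corollary \ref{cor:max}, and sum over $\alpha$. The result is $(A-C)\|e^{\lam/2}h_\nu\|^2\leq o(1)$. Taking $A>C$ gives $h_\nu\to0$, that is, $\Psi^+f_\nu\to0$. Conjugation and \eqref{eq:ell} then give $f_\nu\to0$, which proves (b).

The equivalence of (b) and (d) is proved in Appendix \ref{app}. \qed

\section{Domains without Property (P)}

In this section we prove Theorem \ref{thm:example}. We write the points of $\C^n$ as
\[
(z,z',z'',w)\in\C\times\C^{n-1-p}\times\C^{p-1}\times\C .
\]
For Corollary \ref{cor:C2}, the variables $z'$ and $z''$ are absent.

\subsection{A family of hypersurfaces}
Let $f,g\in C_c^\infty(\C)$ satisfy $0\leq2g\leq f$. Choose smooth functions $\theta$, $\beta$, $\phi$ on $\C$, with $\theta$ real, that solve in turn
\[
\Delta\theta=-g,\qquad(e^{i\theta}\beta)_z=-\tfrac i4e^{i\theta}f,\qquad\phi_{\bar z}=-e^{-i\theta}\beta .
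\]
With $\alpha=i\theta_{\bar z}$, we have $\alpha_z=-ig/4$ and $\beta_z-\bar\alpha\beta=-if/4$. Define
\[
\rho_0=|z'|^2-\Imm\big(e^{i\theta(z)}(w-\phi(z))\big),\qquad S=\{\rho_0=0\}.
\]
We use the coordinates $(z,z',z'',t)$ on $S$ given by $w=e^{-i\theta}(t+i|z'|^2)+\phi$. The vector fields
\[
L=\p_z+(\bar\alpha t+\bar\beta)\p_t+\bar\alpha\sum_jz_j'\p_{z_j'},\qquad L_j'=\p_{z'_j}+i\bar z_j'\p_t,\qquad\p_{z_l''}
\]
form a frame of $T^{1,0}(S)$, since their conjugates annihilate $z$, $z'$, $z''$, and $w$. Direct computation gives $[L,\Lb_j']=0$, $[L_j',\Lb_k']=-2i\delta_{jk}\p_t$, and
\begin{equation}\label{eq:curv}
[L,\Lb]=-\frac i2(f+tg)\p_t-\frac{ig}4\sum_j\big(z_j'L_j'+\bar z_j'\Lb_j'\big).
\end{equation}
With respect to $-i\p_t$, the Levi form is thus diagonal in this frame. Its entries are $\frac12(f+tg)$, then $2$ with multiplicity $n-1-p$, and $0$ with multiplicity $p-1$. Since $\dbar\rho_0(-i\p_t)=-1/2$, the side $\rho_0<0$ is the pseudoconvex one where $|t|<1$. On bounded subsets of $S\cap\{|t|<1\}$,
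\begin{equation}\label{eq:comp}
\sigma_p\approx f\approx c(L,\Lb).
\end{equation}
In particular, $L$ satisfies condition (1) of Definition \ref{defn:D} at level $p$.

\subsection{Holonomy}
The real fields $X=L+\Lb$ and $Y=i(L-\Lb)$ project to $\p_x$ and $\p_y$, where $z=x+iy$. They define a parallel transport of the fiber $\{(z',z'',t)\}$ along paths in $\C$ by
\[
\dot t=2\Rre\big((\bar\alpha t+\bar\beta)\dot z\big),\qquad\dot z'=\bar\alpha\dot z\,z',\qquad\dot z''=0 .
\]
Transport acts on $t$ by an increasing affine map, multiplies $z'$ by a scalar, and fixes $z''$. Hence \emph{the commutator of two holonomies at the same base point is a translation in $t$}.

We work over the square $\square=[-1,1]^2$. Along a path in $\square$ of length at most $\ell\leq1$, the Jacobian of the transport is bounded above and below, and the action on $t$ is $t\mapsto(1+O(\ell))t+O(\ell)$. A \emph{lasso} around a disc $D$ is a loop that follows a path to the boundary of $D$, goes once around it clockwise, and returns along the same path.

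\begin{lem}\label{lem:hol}
The holonomy of a lasso in $\square$ of small length $\ell$ around $D$ acts on $t$ by $t\mapsto(1+\mu)t+\tau$, where
\[
\mu=(1+O(\ell))\int_Dg,\qquad\tau=(1+O(\ell))\int_Df .
\]
\end{lem}

\begin{proof}
Consider only the variables $(z,t)$. By \eqref{eq:curv}, $[X,Y]=-(f+tg)\p_t$ in these variables. Transport along rays from the center of $D$ defines a new fiber coordinate $\tilde t$, with $t=(1+O(\ell))\tilde t+O(\ell)$. Since $0\leq g\leq f$, we get $[X,Y]=-(\tilde f+\tilde tg)\p_{\tilde t}$ with $\tilde f=(1+O(\ell))f$.

In polar coordinates $(\varrho,\vartheta)$, the lifts of the coordinate fields are $\p_\varrho$ and $\p_\vartheta-(a\tilde t+b)\p_{\tilde t}$. Their bracket is $\varrho[X,Y]$, so $a=\int_0^\varrho g\,\varrho\,d\varrho$ and $b=\int_0^\varrho\tilde f\,\varrho\,d\varrho$. Along the clockwise circle, transport solves $\dot{\tilde t}=a\tilde t+b$ with $a,b\geq0$. It is therefore the map $\tilde t\mapsto e^{\int_Dg}\,\tilde t+\tilde\tau$, where
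\[
\int_D\tilde f\leq\tilde\tau\leq e^{\int_Dg}\int_D\tilde f .
\]
Returning to the coordinate $t$ at the base point conjugates this map by an affine map $O(\ell)$-close to the identity. This changes the translation part by $O(\ell)\int_Df$.
\end{proof}

\subsection{The choice of $f$ and $g$}
Let $B_0=10$ and $B_{k+1}=2B_k^2$. Writing $B=B_k$, put
\[
\ell_k=B^{-2},\qquad\delta_k=\frac{\ell_k}{100B},\qquad r_k=e^{-B^6},
\]
\[
\mathcal A_k=\{B^{10}+dB^i:0\leq d<B,\ 0\leq i\leq19\}\cup\{B^{20}\},
\]
where $d$ and $i$ are integers. The set $\mathcal A_k$ lies in $[B^{10},B^{20}]$ and has at most $21B$ elements. Expanding $j-20B^{10}$ in base $B$ shows that
\begin{equation}\label{eq:basis}
\begin{gathered}
\text{every integer $j$ with $20B_k^{10}\leq j<20B_{k+1}^{10}$ is a sum of}\\
\text{at least $20$ and at most $20+20\cdot2^{10}$ elements of $\mathcal A_k$,}
\end{gathered}
\end{equation}
with repetitions allowed.

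We choose disjoint discs, called \emph{holes}, by induction on $k\geq0$. Divide $\square$ into closed cells of side $\ell_k$. A cell is \emph{free} if it meets the closure of no hole of an earlier generation. In each free cell place two holes of radius $r_k$ for each $a\in\mathcal A_k$, one of type I and one of type II, and call $a$ their \emph{exponent}. Their centers lie $\delta_k$ apart on the horizontal midline of the cell, within $\ell_k/4$ of its center. Generation $k$ has at most $168B_k^5$ holes.

Fix $\varphi\in C^\infty(\C)$ with integral one that is positive on the open unit disc and zero elsewhere. On a hole of generation $k$ with center $z_H$ and exponent $a$, let $\varphi_H=2^{-a}r_k^{-2}\varphi((z-z_H)/r_k)$ and set
\[
(f,g)=(\varphi_H,0)\ \text{ for type I},\qquad(f,g)=(2\varphi_H,\varphi_H)\ \text{ for type II}.
\]
Off the holes, set $f=g=0$. The $C^s$ norm of $\varphi_H$ is at most $C_s2^{-B_k^{10}}e^{(s+2)B_k^6}$, so $f$ and $g$ are smooth. Because $B_{k+1}^{10}=2^{10}B_k^{20}$, the integral of $f$ over all holes of generations later than $k$ is $o(2^{-B_k^{20}})$.

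\begin{lem}\label{lem:loop}
Let $j$ be large, and let $k$ be determined by \eqref{eq:basis}. Let $Q_0$ be a free cell of generation $k$. There is a loop $\gamma$ of length at most $C\ell_k$, based at the center of $Q_0$, with the following property. For every $y\in\C$ with $|y|\leq\delta_k/10$, the loop $\gamma+y$ lies in $Q_0$, and its holonomy is a translation in $t$ by $(1+o(1))2^{-j}$. Here $o(1)\to0$ as $j\to\infty$, uniformly in $Q_0$ and $y$.
\end{lem}

\begin{proof}
For each hole of generation $k$ in $Q_0$, take a lasso from the center of $Q_0$, with a straight tail, around the concentric disc of radius $\delta_k/2$. After translation by $y$, this disc contains the given hole and meets no other hole of generation at most $k$. By Lemma \ref{lem:hol}, the holonomy around a hole of exponent $a$ satisfies
\[
\begin{array}{lll}
\mu=o(2^{-a}),&\tau=(1+o(1))2^{-a}&\text{for type I},\\[2pt]
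\mu=(1+o(1))2^{-a},\quad&\tau=O(2^{-a})&\text{for type II}.
\end{array}
\]
If $g_i(t)=(1+\mu_i)t+\tau_i$, then
\[
g_1g_0g_1^{-1}g_0^{-1}(t)=t+\mu_1\tau_0-\mu_0\tau_1 .
\]
Write $j=a_0+\dots+a_s$ as in \eqref{eq:basis}. Let $g_0$ be the holonomy of the type I hole with exponent $a_0$. For $i\geq1$, let $g_i$ be that of the type II hole with exponent $a_i$. Then $[g_1,g_0]$ is a translation by $(1+o(1))2^{-a_0-a_1}$, and each further commutator with $g_i$ multiplies the length of the translation by $\mu_i$. Let $\gamma$ be the loop that corresponds to $[g_s,[\dots,[g_1,g_0]]]$. Since $s$ is bounded, $\gamma$ has the stated properties.
\end{proof}

\subsection{Verification of \CRD{p}}

\begin{prop}\label{prop:D}
$S$ satisfies \CRD{p} at every point with $|t|<1$ that lies over the interior of $\square$.
\end{prop}

\begin{proof}
We use the single field $L$ on a bounded chart $U\subset\square\times\{|t|<1\}$, and verify \eqref{eq:FK} with $\En(v)=\|Xv\|^2+\|Yv\|^2$. Let $v$ have $r$-displaceable support. By \eqref{eq:comp}, $v$ is supported over $\{z\in\square:f(z)<Cr\}$.

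Choose a smooth even $\psi$ supported in $\{1\leq|\xi|\leq4\}$ with $\sum_{j\in\mathbb Z}\psi(2^{-j}\xi)^2=1$ for $\xi\neq0$. Put $v_j=\psi(2^{-j}D_t)v$. This function is supported over the same set in the $z$-plane. The only term of $X$ or $Y$ that does not commute with $\psi(2^{-j}D_t)$ is a bounded multiple of $t\p_t$. Up to sign, the commutator with $t\p_t$ is the multiplier $(\xi\psi')(2^{-j}D_t)$. Hence
\begin{equation}\label{eq:sum}
\sum_j\big(\En(v_j)+\|v_j\|^2\big)\leq C\big(\En(v)+\|v\|^2\big).
\end{equation}
We claim that for each $\ep>0$ there are $j_0$ and $r_0$ such that
\begin{equation}\label{eq:band}
\|v_j\|^2\leq\ep\big(\En(v_j)+\|v_j\|^2\big)\qquad\text{if }j\geq j_0\text{ and }r\leq r_0 .
\end{equation}

Let $V(z)$ be the $L^2$ norm of $v_j$ on the fiber over $z$. Let $J(z)$ be the integral of $|Xv_j|^2+|Yv_j|^2+|v_j|^2$ over that fiber. The fiber components of $X$ and $Y$ have bounded divergence, so differentiating $V^2$ gives
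\begin{equation}\label{eq:dia}
|\nabla V|^2+V^2\leq CJ .
\end{equation}

Let $k$, $Q_0$, and $\gamma$ be as in Lemma \ref{lem:loop}. Let $D_0$ be the disc of radius $\delta_k/10$ about the center $z_0$ of $Q_0$. If $h=(1+o(1))2^{-j}$ and $j$ is large, then $|e^{ih\xi}-1|\geq1/2$ for $2^j\leq|\xi|\leq2^{j+2}$. Thus $V(z_0+y)$ is at most twice the fiber norm of the difference between $v_j$ and its composition with the holonomy of $\gamma+y$. This difference is an integral of $Xv_j$ and $Yv_j$ along the lifts of $\gamma+y$. Therefore
\[
V(z_0+y)^2\leq C\ell_k\int_{\gamma+y}J\,ds .
\]
Integrating in $y$ gives $\int_{D_0}V^2\leq C\ell_k^2\int_{Q_0}J$. By Poincar\'e's inequality on $Q_0$ and \eqref{eq:dia},
\begin{equation}\label{eq:cell}
\int_{Q_0}V^2\leq C\frac{\ell_k^2}{\delta_k^2}\Big(\int_{D_0}V^2+\ell_k^2\int_{Q_0}|\nabla V|^2\Big)\leq CB_k^{-2}\int_{Q_0}J .
\end{equation}

It remains to treat the set $\mathcal R$ of points of $\square$ where $f<Cr$ and that lie in no free cell of generation $k$. Such a point either has $0<f<Cr$, or lies outside all holes and within $2\ell_k$ of a hole of an earlier generation. The radii of all the holes have a finite sum, and the number of earlier holes is at most $CB_{k-1}^5$. Hence
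\[
|\mathcal R|\leq|\{0<f<Cr\}|+C\ell_k+CB_{k-1}^5\ell_k^2 .
\]
Since $\ell_k^2\leq B_{k-1}^{-8}$, this tends to zero as $r\to0$ and $k\to\infty$. By the Sobolev inequality in the plane and \eqref{eq:dia},
\[
\int_{\mathcal R}V^2\leq|\mathcal R|^{1/2}\|V\|_{L^4}^2\leq C|\mathcal R|^{1/2}\int_\C J .
\]
Adding this to the sum of \eqref{eq:cell} over the free cells proves \eqref{eq:band}.

Finally, let $h<r$ displace the support of $v$. By \eqref{eq:sum} and \eqref{eq:band},
\begin{align*}
2\|v\|^2=\|v(\cdot+h\bt)-v\|^2&\leq C(2^{j_0}r)^2\|v\|^2+4\sum_{j\geq j_0}\|v_j\|^2\\
&\leq C(2^{j_0}r)^2\|v\|^2+C\ep\big(\En(v)+\|v\|^2\big).
\end{align*}
Choosing first $\ep$ and then $r$ small gives \eqref{eq:FK} with any prescribed $A$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}
We first show that the holes have small capacity. For a hole $H$ of generation $k$, let $\chi_H$ be zero on $H$, one outside the concentric disc of radius $\sqrt{r_k}$, and harmonic in between. Then $\int|\nabla\chi_H|^2=4\pi B_k^{-6}$. The function $\chi=\inf_H\chi_H$ therefore satisfies
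\[
\int|\nabla\chi|^2\leq\sum_k168B_k^5\cdot4\pi B_k^{-6}<\infty .
\]
It vanishes wherever $f>0$. The enlarged discs have total area less than one, so $\{\chi=1\}$ has a point of density $z_*$ in the interior of $\square$. Let $x_*\in S$ be the point with coordinates $(z_*,0,0,0)$.

\emph{The domain.} We close up $S$ by a standard bump (compare \cite{Ama84}). Near $x_*$, pseudoconvexity of $S$ gives a constant $C$ such that, for all $(1,0)$ vectors $\xi$,
\[
\p\dbar\rho_0(\xi,\bar\xi)\geq-C|\rho_0||\xi|^2-C|\xi||\p\rho_0(\xi)| .
\]
Let $s(x)=|x-x_*|^2-R^2$. Let $\Theta(s)=e^{-1/s}$ for $s>0$ and $\Theta(s)=0$ for $s\leq0$. Take $R$ so small that, on the ball $|x-x_*|\leq2R$, the inequality above holds, $z$ is interior to $\square$, $|t|<1$ on $S$, and
\[
\Theta'\geq4C\Theta,\qquad\Theta''\geq C^2\Theta' .
\]
Put $\rho=\rho_0+\kappa\Theta(s)$. Here $\kappa>0$ is a regular value of $-\rho_0/\Theta(s)$ on $\{s>0\}$, so large that $\rho>0$ on the sphere $|x-x_*|=2R$. Let $\Omega$ be the component of $\{\rho<0\}$ in the ball that has $x_*$ in its boundary. Then $M=b\Omega$ is smooth and is contained in $S$ where $s\leq0$.

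At a point of $M$ with $s>0$, a complex tangent vector $\xi\neq0$ satisfies $\p\rho_0(\xi)=-\kappa\Theta'\p s(\xi)$, and $\rho_0=-\kappa\Theta$. So
\[
\kappa^{-1}\p\dbar\rho(\xi,\bar\xi)\geq(\Theta'-C\Theta)|\xi|^2-C\Theta'|\xi||\p s(\xi)|+\Theta''|\p s(\xi)|^2\geq\tfrac12\Theta'|\xi|^2>0 .
\]
Thus $\Omega$ is pseudoconvex.

The set $E=M\cap\{s=0\}$ satisfies \CRP{1}, with the weights $\frac12+As$. Property \CRD{p} holds trivially where $s>0$, and by Proposition \ref{prop:D} where $s<0$. So $M$ satisfies $(H_p)$. If $p=n-1$, then (b) of Theorem \ref{thm:iff} holds by Section \ref{sec:iff}, and so $N_{n-1}$ is compact.

\emph{Failure of $(P_p)$ and its variants.} Let $K=M\cap\{s<0,\ f=0\}$. On $K$ we have $[L,\Lb]=0$, and the fields $L/|L|$ and $\p_{z_l''}$ form an orthonormal basis of the $p$-dimensional kernel of the Levi form. At points of $K$, the trace over this kernel of the complex Hessian of $\lam$, or of its CR Hessian, is
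\[
\mathcal D\lam=\frac{(L\Lb+\Lb L)\lam}{2|L|^2}+\sum_l\lam_{z_l''\bar z_l''} .
\]
Put $|\nabla'\lam|^2=|L\lam|^2/|L|^2+\sum_l|\lam_{z_l''}|^2$.

Each of the three properties would give a constant $C_0$ and, for every $A$, a real $C^2$ function $\lam$ on $M$ with
\[
\mathcal D\lam\geq A\quad\text{and}\quad|\nabla'\lam|^2\leq C_0\mathcal D\lam\quad\text{on }K .
\]
For $(\tilde P_p)$ this is the self-bounded gradient condition of \cite{McN02}. For $(P_p)$ and \CRP{p}, replace the bounded weight $\lam$ by $e^\lam$.

Let $v=\chi(z)\zeta$, where $\zeta$ is a cutoff on $M$ supported near $x_*$ with $\zeta(x_*)=1$. Then $v$ is a nonzero element of $H^1(M)$ that vanishes off $K$. Integrating by parts,
\[
\int v^2\mathcal D\lam\leq C\int(|\nabla v|+|v|)\,|v|\,|\nabla'\lam|\leq C\|v\|_1\Big(C_0\int v^2\mathcal D\lam\Big)^{1/2}.
\]
Hence $A\|v\|^2\leq C\|v\|_1^2$ for every $A$, which is absurd. This proves Theorem \ref{thm:example}. Corollary \ref{cor:C2} is the case $n=2$, combined with Theorem \ref{thm:main}. \qed

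\medskip

The twist is essential. Take $n=2$, keep $f$, replace $g$ by zero, and take $\theta=0$ and $\beta$ to be a Cauchy transform. The Levi form changes only by a bounded factor. Let $b_k$ be the part of the form $\bar\beta\,dz+\beta\,d\bar z$ produced by the holes of generation at most $k$. Outside these holes it is closed, and its periods are integer multiples of $2^{-B_k^{20}}$. With $\tau_k=2\pi\cdot2^{B_k^{20}}$, the functions $\chi\zeta\exp\big(i\tau_k(t-\int b_k)\big)$ are therefore well defined. They are bounded in $W(M)$, because $\tau_k$ times the contribution of the later holes tends to zero uniformly. They are also weakly null and of constant norm, so compactness fails, as it does in \cite{CF05}. Thus the size of the Levi form alone does not decide compactness, even in $\C^2$.

\appendix
\section{The $\dbar$-Neumann Operator on $(0,n-1)$-Forms}\label{app}

We prove that (b) and (d) of Theorem \ref{thm:iff} are equivalent. The argument is of the kind found in \cite{Mat97,Koh02,Kha16}, and is included for completeness. Let $\rho$ be a defining function of $\Omega$ and let $L_{jk}=\rho_{z_k}\p_{z_j}-\rho_{z_j}\p_{z_k}$. These fields span $T^{1,0}(M)$. For $f\in C^\infty(\overline\Omega)$, put
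\[
\|f\|_*=\|f\|+\|\dbar f\|+\sum_{j,k}\|L_{jk}f\| .
\]

Identify a $(0,n-1)$-form with a vector $u=(u_1,\dots,u_n)$, so that $\dbar u$ corresponds to $\sum\p_{\bar z_j}u_j$ and $\dbar^*u$ has the components $\p_{z_j}u_k-\p_{z_k}u_j$. A smooth $u$ is in $\Dom(\dbar^*)$ exactly when it is a multiple of $(\rho_{z_j})$ on $M$, and such forms are dense in the graph norm. Write $u_j=f\rho_{z_j}+u_j'$, where $f$ is a combination of the $u_k$ with fixed smooth coefficients and $u'=0$ on $M$.

The Morrey--Kohn formula \cite[Chapter 2]{Str10} bounds all the derivatives $\p_{\bar z_k}u_j$ by the graph norm. It therefore bounds $\|\dbar f\|$ and $\|u'\|_1$, and the formula for $\dbar^*u$ then bounds $\|L_{jk}f\|$. Conversely, $\|f\|_*$ bounds the graph norm of $(f\rho_{z_j})$. By interior ellipticity of $\dbar$, it follows that (d) holds if and only if sets bounded in $\|\cdot\|_*$ are precompact in $L^2(\Omega)$.

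Let $\Pi$ be the Poisson operator, so that $\|\Pi b\|\approx\|b\|_{-1/2}$. The function $f-\Pi(f|_M)$ has $H^1$ norm at most $C\|\dbar f\|$, so it is enough to consider $f=\Pi b$. For every smooth vector field $X$ tangent to $M$,
\begin{equation}\label{eq:poisson}
\|X\Pi b-\Pi Xb\|\leq C\|b\|_{-1/2} .
\end{equation}
Indeed, $w=X\Pi b-\Pi Xb$ vanishes on $M$, and $\Delta w=[\Delta,X]\Pi b$. If $\varphi$ is smooth and vanishes on $M$, two integrations by parts give
\[
|(w,\Delta\varphi)|=|([\Delta,X]\Pi b,\varphi)|\leq C\big(\|\Pi b\|+\|b\|_{-1/2}\big)\|\varphi\|_2,
\]
and $\|\varphi\|_2\leq C\|\Delta\varphi\|$.

Apply \eqref{eq:poisson} with $X=L_{jk}$ and $X=\Lb_{jk}$. It shows that $\|\Pi b\|_*$ bounds the norm of $\Lambda^{-1/2}b$ in $W(M)$. Hence (b) implies (d).

Conversely, $\p_{\bar z_k}\Pi b=\Pi(R_kb)$, where $R_k$ is a first order pseudodifferential operator on $M$ built from the Dirichlet-to-Neumann map. That map has principal symbol $|\xi|$, so the principal symbols of the $R_k$ all vanish on one half of $\Sigma$. Let $\Psi$ be the operator $\Psi^\pm$ that corresponds to this half. The principal symbol of $R_k\Psi$ vanishes on $\Sigma$. Modulo order zero, $R_k\Psi$ is therefore a sum of operators of order zero composed with the fields $L_{jl}$ and $\Lb_{jl}$.

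Now let $f_\nu$ be smooth, real, weakly null, and bounded in $W(M)$, and put $b_\nu=\Psi\Lambda^{1/2}f_\nu$. By the last remark and \eqref{eq:poisson}, $\|\Pi b_\nu\|_*$ is bounded. If (d) holds, then $b_\nu\to0$ in $H^{-1/2}$, so $\Psi f_\nu\to0$ in $L^2$. Conjugation and \eqref{eq:ell} give $f_\nu\to0$. Hence (d) implies (b). \qed

\end{document}
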